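\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\newtheorem*{Example}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Hall's Ray for Every Translation Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1947, M.~Hall showed that the Lagrange spectrum contains a half-line. Artigiani, Marchese and Ulcigrai extended this to the approximation of directions by saddle connections on a Veech surface. We remove the Veech hypothesis: the Lagrange spectrum of every translation surface contains a half-line, which can be chosen to depend only on the stratum. The Veech group is replaced by a reversibility property of bounded paths in a Teichm\"uller disc, which we derive from an entropy inequality. We also show that each large value $L$ is taken on a set of directions of Hausdorff dimension at least $1-C/\log L$.
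\end{abstract}

\maketitle

\section{Introduction}
Let $x$ be an irrational number, with regular continued fraction expansion $x=[a_0;a_1,a_2,\ldots]$. How well $x$ can be approximated by rationals is measured by its Lagrange value
$$
L(x)=\limsup_{p\in\Z,\ q\to\infty}\frac{1}{q\,|qx-p|}.
$$
Perron's formula expresses this value in terms of the past and the future of the expansion:
\begin{equation}\label{eq:perron}
L(x)=\limsup_{n\to\infty}\big([0;a_n,\ldots,a_1]+a_{n+1}+[0;a_{n+2},a_{n+3},\ldots]\big).
\end{equation}
The set of all values $L(x)$ is the \emph{Lagrange spectrum}; see \cite{CF}. It begins with the isolated points $\sqrt5$ and $\sqrt8$. Its other end is described by a classical theorem from \cite{H}.

\begin{Theorem}\textbf{\emph{(Hall)}}
Every sufficiently large real number belongs to the Lagrange spectrum.
\end{Theorem}

A half-line in such a spectrum is called a \emph{Hall ray}. The proof has two parts. One first writes a given large number as the sum of an integer, a past and a future, where the last two have small partial quotients. One then strings together longer and longer central blocks of the resulting two-sided sequence. The second part is easy, because any block can be appended to any finite expansion.

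In \cite{HMU}, Hubert, Marchese and Ulcigrai introduced Lagrange spectra for translation surfaces. Real numbers are replaced by directions $\theta$ on a surface $X$, and rationals by saddle connections. Each direction has a Lagrange value $L_X(\theta)$, and these values form the spectrum $\mathcal L(X)$. The square torus gives the classical spectrum. A Hall ray was found in \cite{HMU} for square-tiled surfaces, and then in \cite{AMU1} for all Veech surfaces, that is, for surfaces whose stabilizer in $SL(2,\R)$ is a lattice.

\begin{Theorem}\textbf{\emph{(Artigiani, Marchese, Ulcigrai)}}\label{th:AMU}
For every Veech surface $X$ there is a number $r(X)$ such that $[r(X),\infty)\subset\mathcal L(X)$.
\end{Theorem}

Hall rays are also known for the cusps of hyperbolic surfaces of finite area \cite{AMU2}, and of negatively curved manifolds of dimension at least three \cite{PP}.

The proof of Theorem~\ref{th:AMU} codes geodesics by means of the lattice, so that blocks can again be appended freely. A general surface has no such lattice. There are still many directions with $L_X(\theta)<\infty$, by \cite{KW}, \cite{CCM} and \cite{MTW}. To prescribe the value, however, one must steer the Teichm\"uller geodesic in a moduli space of large dimension, with $\theta$ as the only parameter. The equidistribution theorems of \cite{EM} and \cite{EMM} do not provide this, since the geodesic has to stay bounded, and the bounded directions form a null set.

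Our main result is that Theorem~\ref{th:AMU} holds without any hypothesis on the surface. The definitions are given in Section~\ref{sec:surfaces} and the proof in Section~\ref{sec:hall}.

\begin{Theorem}\label{th:main}
For every stratum $\cH$ of translation surfaces of area one, with marked points allowed, there is a number $L_0$ such that
$$
[L_0,\infty)\subset\mathcal L(X)\qquad\text{for every } X\in\cH .
$$
\end{Theorem}

The theorem applies in particular to the billiard in any rational polygon. It also shows that the spectrum of every closed $SL(2,\R)$-invariant locus contains a Hall ray, a question raised in \cite{AMU1} for loci without Veech surfaces. The number $L_0$ comes from a compactness argument and is not explicit. In Theorem~\ref{th:dimension} we bound from below the dimension of the set of directions with a given value.

The main step is taken in Section~\ref{sec:reversing}. We consider the surfaces that can be approached from $X$ along bounded paths which never turn back, and show that in a minimal set of such surfaces every path can also be run backwards. This gives as much freedom to choose the past as to choose the future. If it failed, the position of a certain random walk would reveal the direction from which the walk came. An entropy inequality rules this out.

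Entropy is used to pass from invariance in one direction to invariance in the opposite direction in the last part of \cite{EM}. The quantity that we estimate is a form of the Furstenberg entropy, for which see \cite{BRH}; a short proof that stationary measures on tori are invariant is given in \cite{SM}. Our comparison of round and elongated Gaussians is akin to the multislicing estimates of \cite{BH} and \cite{BZ}, and the entropy of Gaussian smoothings across scales is used by Kittle \cite{K}. The subharmonicity of the Hodge norm, which we extend to an averaged entropy, goes back to Kontsevich and Forni; see \cite{F}. We use no measure classification theorem.

\section{Translation surfaces}\label{sec:surfaces}
A translation surface $X$ consists of a compact Riemann surface $S$, a non-zero holomorphic $1$-form, and a finite non-empty set $\Sigma\subset S$ containing the zeros of the form. Our surfaces have area one. A \emph{saddle connection} is a straight segment that meets $\Sigma$ exactly in its endpoints. Integrating the form over the oriented saddle connections gives a discrete set $\Hol(X)\subset\R^2$. We write $\sigma(X)$ for the square of the length of a shortest saddle connection.

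Fix a stratum $\cH$. The function $\sigma$ is continuous on $\cH$, and the sets $\{\sigma\ge\eta\}$ with $\eta>0$ are compact. We label the points of $\Sigma$ and add a level three structure. This replaces $\cH$ by a finite cover and does not affect $\Hol(X)$. Without the condition on the area, the stratum is then a manifold with period coordinates in
$$
H^1(S,\Sigma;\R)\otimes\R^2\cong\R^d .
$$
Changes of coordinates act on the first factor by integral unimodular matrices, and $G=SL(2,\R)$ acts on the second factor. For $z=x+iy$ in the upper half-plane $\HH$, put
$$
g_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\quad
r_\theta=\begin{pmatrix}\cos\frac\theta2&-\sin\frac\theta2\\[2pt] \sin\frac\theta2&\cos\frac\theta2\end{pmatrix},\quad
A_z=\frac1{\sqrt y}\begin{pmatrix}1&-x\\0&y\end{pmatrix}.
$$
For an angle $\theta$ we write $|\theta|$ for its distance to $2\pi\Z$.

\begin{Definition}
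The Lagrange spectrum $\mathcal L(X)$ is the set of values of
$$
L_X(\theta)=\limsup_{(p,q)\in\Hol(r_\theta X),\ |q|\to\infty}\frac1{|pq|}.
$$
\end{Definition}

If $\sigma(g_tr_\theta X)$ is bounded away from zero for $t\ge0$, then Vorobets' identity \cite[Proposition~1.1]{HMU} states that
\begin{equation}\label{eq:vorobets}
\liminf_{t\to\infty}\sigma(g_tr_\theta X)=\frac{2}{L_X(\theta)}.
\end{equation}

For $g\in G$ let $[g]$ be the point $z\in\HH$ with $g\in SO(2)A_z$. We give $\HH$ the metric of curvature $-1$. Then $t\mapsto[g_tg]$ is a geodesic of unit speed, so we may think of $g$ as a unit tangent vector at $[g]$. Multiplication by $r_\theta$ on the left turns this vector through the angle $\theta$. For $Y\in\cH$ put
$$
\sigma_Y(z)=\sigma(A_zY)=\min_{(p,q)\in\Hol(Y)}\frac{|p-qz|^2}{y}.
$$
We often use that $\log\sigma_Y$ is $1$-Lipschitz on $\HH$. On the geodesic with \emph{past} endpoint $x$ and \emph{future} endpoint $x'>x$, the infimum of $|p-qz|^2/y$ equals $2/V_v(x,x')$, where $v=(p,q)$ and
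\begin{equation}\label{eq:value}
V_v(x,x')=\frac{x'-x}{|p-qx|\,|p-qx'|}.
\end{equation}
For $v=(1,0)$ this is $x'-x$, which corresponds to the sum in (\ref{eq:perron}).

We need the non-divergence theorem of Minsky and Weiss \cite[Theorem~6.3]{MW}. Since $x\mapsto A_{x+iy}Y$ is an orbit of the horocycle flow, it can be stated as follows.

\begin{Theorem}\textbf{\emph{(\cite{MW})}}\label{th:MW}
There are constants $C_0\ge1$, $\alpha>0$ and $\sigma_0\in(0,1]$, depending only on $\cH$, with the following property. Let $Y\in\cH$, let $J$ be a compact interval, and let $y>0$ and $0<\rho\le\sigma_0$. Suppose that
$$
\max_{x\in J}\frac{|p-q(x+iy)|^2}{y}\ge\rho\qquad\text{for all }(p,q)\in\Hol(Y).
$$
Then for every $\eta>0$ the set $\{x\in J:\sigma_Y(x+iy)\le\eta\}$ has measure at most $C_0(\eta/\rho)^\alpha|J|$.
\end{Theorem}

Suppose that $x_0\in J$ and $|J|\ge by_0$, where $0<b\le1$. The maximum of $|p-qx|$ on $J$ is at least $|p-qx_0|$ and at least $|q|by_0/2$. So at height $y=y_0e^{-t}$ the hypothesis of Theorem~\ref{th:MW} holds with
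\begin{equation}\label{eq:rho}
\rho=\min\left\{\sigma_0,\ \tfrac18b^2e^t\sigma_Y(x_0+iy_0)\right\}.
\end{equation}

For the rest of the paper we fix $T$ so large that
\begin{equation}\label{eq:T}
\log T>6d+22\qquad\text{and}\qquad 2C_0(192e^{-T})^\alpha\le 1/T,
\end{equation}
and we put
$$
\eps=\sigma_0e^{-T},\qquad K=\{\sigma\ge\eps\},\qquad K^\circ=\{\sigma>\eps\},\qquad N=\lceil4\pi e^T\rceil .
$$
Let $\Theta$ be the subgroup of order $N$ of $\R/4\pi\Z$. Between consecutive elements of $\Theta$, the curve $\theta\mapsto[g_Tr_\theta]$ has length at most $1/2$. For any $\theta_0$, at most $N/T$ elements $\theta\in\Theta$ satisfy $|\theta-\theta_0|<1/T$.

\begin{Lemma}\label{lem:circle}
If $t\ge0$ and $e^t\sigma(Y)\ge\sigma_0$, then the angles $\theta$ with $\sigma(g_tr_\theta Y)\le6\eps$ make up a proportion at most $1/T$ of the circle. If $Y\in K$, then at most $N/T$ elements $\theta\in\Theta$ satisfy $\sigma(g_Tr_\theta Y)\le2\eps$.
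\end{Lemma}

\begin{proof}
As $Y$ may be rotated, it suffices to treat $-\pi/2\le\theta\le\pi/2$. Put $x=\tan(\theta/2)$. Then $g_tr_\theta$ is the product of a lower triangular matrix of norm at most $2$ and $A_{x+ie^{-t}}$. So the angles in question satisfy $\sigma_Y(x+ie^{-t})\le24\eps$. By (\ref{eq:rho}), Theorem~\ref{th:MW} applies on $J=[-1,1]$ with $\rho=\sigma_0/8$, and (\ref{eq:T}) gives the first claim. The second claim follows from the first, since $\sigma(g_Tr_\theta Y)$ changes by a factor at most $e^{1/2}$ between consecutive elements of $\Theta$.
\end{proof}

We build geodesics from the \emph{moves}
$$
m(t,\theta)=r_\pi g_tr_\theta,\qquad t\ge T.
$$
Such a move turns a tangent vector through $\theta$, carries it a distance $t$, and then makes it point back to where it came from. As $g_tr_\pi=r_\pi g_{-t}$, we have
\begin{equation}\label{eq:back}
m(t,2\pi-\psi)\,r_\psi\,m(t,\theta)=r_\theta\qquad\text{for all }\psi .
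\end{equation}
A move is \emph{forward} if $|\theta|\ge1/T$. A \emph{path} is a broken geodesic with vertices $w_0=i,w_1,w_2,\ldots$, whose sides have lengths $t_j=\dist(w_j,w_{j+1})\ge T$ and meet at angles at least $1/T$. A sequence of moves $m_1,m_2,\ldots$, all forward except perhaps the first, gives the path $w_j=[m_j\cdots m_1]$.

\begin{Lemma}\label{lem:path}
Every infinite path converges to a point $\xi\in\partial\HH$. Each $w_j$ lies within distance $T/3$ of the ray from $i$ to $\xi$, and the angle at $w_j$ between $w_{j+1}$ and $\xi$ is at most $8Te^{-t_j}$.
\end{Lemma}

\begin{proof}
In a hyperbolic triangle, the angles $\gamma,\gamma'$ at the ends of a side of length $t$ satisfy $\tan(\gamma/2)\tan(\gamma'/2)\le e^{-t}$. Hence $\gamma'\ge1/(2T)$ implies $\gamma\le8Te^{-t}$. Also $8Te^{-T}\le1/(4T)$. Downward induction on $j$ now shows that for $j<n$ the angle at $w_j$ between $w_{j+1}$ and $w_n$ is at most $8Te^{-t_j}$.

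The same argument applies to the reversed path. So for $0<j<n$ the angle at $w_j$ between $w_0$ and $w_n$ is at least $1/(2T)$. The distance $D$ from $w_j$ to the segment $[w_0,w_n]$ therefore satisfies $\cosh D\le1/\sin(1/(4T))$, and thus $D\le T/3$. In particular $\dist(w_0,w_{j+1})\ge\dist(w_0,w_j)+T/3$. A subsequence of the segments $[w_0,w_n]$ converges to a ray, which passes within $T/3$ of every $w_j$. Its endpoint is the required $\xi$.
\end{proof}

\section{Reversing bounded paths}\label{sec:reversing}
In this section $H$ denotes the Shannon entropy of a random variable with finitely many values, and $h$ denotes differential entropy.

\subsection{Gaussian smoothing}
Let $\mathcal P$ be the symmetric space of positive definite $d\times d$ matrices. Its geodesics are the curves $Q_s=Q^{1/2}e^{sB}Q^{1/2}$ with $B$ symmetric. We identify $Q\in\mathcal P$ with the Euclidean norm $(v^{\top}Q^{-1}v)^{1/2}$. Let $\delta(Q,Q')$ be the least $b$ such that the two norms agree within a factor $e^b$.

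Let $U$ be a bounded random vector in $\R^d$, and let $W_Q$ be an independent centred Gaussian vector with covariance $Q$. Put
$$
\Phi_u(U;Q)=h(U+e^{-u/2}W_Q),\qquad \Psi_R(U;Q)=\frac1R\int_0^R\Phi_u(U;Q)\,du .
$$
Suppose that $\omega$ is a random variable with finitely many values and that $Q$ is a function of $\omega$. Then $\Phi_u(U\,|\,\omega;Q)$ denotes the mean over $\omega$ of $\Phi_u$, computed for the conditional law of $U$. The next lemma says that averaging over the scale $u$ makes the entropy almost convex on $\mathcal P$.

\begin{Lemma}\label{lem:gauss}
With this notation the following hold.
\begin{enumerate}
\item[($i$)] $|\Phi_u(U;Q)-\Phi_u(U;Q')|\le d\,\delta(Q,Q')$.
\item[($ii$)] Along every geodesic, $\dfrac{d^2}{ds^2}\Psi_R(U;Q_s)\ge-\dfrac{\tr B^2}{2R}$.
\item[($iii$)] If $\omega_0$ is a function of $\omega$, and $Q$ is a function of $\omega_0$, then
$$
\lim_{u\to\infty}\big(\Phi_u(U\,|\,\omega_0;Q)-\Phi_u(U\,|\,\omega;Q)\big)=H(\omega\,|\,\omega_0)-H(\omega\,|\,U,\omega_0).
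$$
In particular, the limit does not depend on $Q$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\varrho$ be the density of $U+W_Q$ and put $\Gamma=-(\nabla^2\log\varrho)(U+W_Q)$. The Fisher information matrix $F=\E\,\Gamma$ is the covariance of
$$
(\nabla\log\varrho)(U+W_Q)=-Q^{-1}\E(W_Q\,|\,U+W_Q),
$$
so $0\le F\le Q^{-1}$. The derivatives with respect to $Q$ in the direction of a symmetric matrix $B$ are
\begin{equation}\label{eq:bruijn}
\partial_B\,h(U+W_Q)=\tfrac12\tr(BF),\qquad \partial_BF=-\E(\Gamma B\Gamma).
\end{equation}
These are de Bruijn's identity and its derivative; see \cite[Lemma~1 and Theorem~3]{PaP}.

A linear change of variables adds a constant to $h$. So in computing derivatives along a geodesic we may assume that $s=0$ and $Q=I$. For the same reason $\Phi_u(U;Q)$ and $h(e^{u/2}U+W_Q)$ differ by a quantity independent of $Q$. Let $F_u$ and $\Gamma_u$ belong to $e^{u/2}U+W_I$, so that $0\le F_u\le I$. The first derivative of $\Phi_u(U;e^{sB})$ is $\frac12\tr(BF_u)$, which has absolute value at most $\frac12d\|B\|$. As $\delta(Q_0,Q_1)=\frac12\|B\|$, this proves ($i$).

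The matrix $F_u$ is $e^{-u}$ times the Fisher information matrix of $U+W_{e^{-u}I}$. Hence (\ref{eq:bruijn}) gives $dF_u/du=\E\,\Gamma_u^2-F_u$. Moreover $\tr(B\Gamma_uB\Gamma_u)\le\tr(B^2\Gamma_u^2)$ by the Cauchy--Schwarz inequality. So at $s=0$,
$$
\frac{d^2}{ds^2}\Phi_u(U;e^{sB})=\tfrac12\tr(B^2F_u)-\tfrac12\,\E\tr(B\Gamma_uB\Gamma_u)\ge-\frac12\,\frac{d}{du}\tr(B^2F_u).
$$
Integrating over $0\le u\le R$ and using $0\le F_u\le I$ proves ($ii$).

Given $\omega_0$, the difference in ($iii$) is the mutual information of $\omega$ and $U+e^{-u/2}W_Q$. By the data processing inequality it is at most the mutual information of $\omega$ and $U$. It converges to the latter, because mutual information is lower semicontinuous under weak convergence.
\end{proof}

\subsection{An entropy inequality}
We now consider a stationary random motion that is close to a jump of length $T$ in a uniformly chosen direction. We show that its endpoint says little more about the motion than its starting point does.

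\begin{Proposition}\label{prop:entropy}
Let $Z$ be a random point of a compact subset of $\cH$, and let $\theta$ be uniform on $\Theta$ and independent of $Z$. Let $m$ be a random element of $G$ with finitely many values, defined on the same probability space, such that $Z'=mZ$ has the same law as $Z$. Then
$$
H(m\,|\,Z)-H(m\,|\,Z')\le d\,\big(3+\E\dist([m],[g_Tr_\theta])\big).
$$
\end{Proposition}

\begin{proof}
We first construct suitable norms. For $v\in H^1(S,\Sigma;\R)\otimes\R^2$, let $\bar v$ be its image in absolute cohomology. The kernel of $H^1(S,\Sigma;\R)\to H^1(S;\R)$ is $\R^\Sigma/\R$, and we give it the standard Euclidean norm. Choose projections $\pi_Y$ onto this kernel that depend continuously on $Y$. Let $\|\cdot\|_{{\rm Ho}(Y)}$ be the Hodge norm. We tensor these norms with the standard norm of $\R^2$, and for a constant $\kappa>0$ we put
$$
\|v\|_Y^2=\|\bar v\|_{{\rm Ho}(Y)}^2+\kappa^2|\pi_Yv|^2 .
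$$
Let $Q(Y,g)$ be the norm whose square is
$$
\|g\bar v\|_{{\rm Ho}(gY)}^2+\kappa^2|g\pi_Yv|^2 .
$$
It depends only on $Y$ and $[g]$. The affine map from $gY$ to $g'Y$ has quasiconformal dilatation $e^t$, where $t=\dist([g],[g'])$. So the Hodge norm and the norm on $\R^2$ each change by a factor at most $e^{t/2}$, and
\begin{equation}\label{eq:lip}
\delta\big(Q(Y,g),Q(Y,g')\big)\le\dist([g],[g']).
\end{equation}

The map $z\mapsto Q(Y,A_z)$ from $\HH$ to $\mathcal P$ is harmonic. Indeed, the period matrix of $A_zY$ is a holomorphic function of $\bar z$, and so a harmonic map into the Siegel space \cite{ES}. The Hodge norm is its image under the standard totally geodesic embedding of the Siegel space in the space of Euclidean norms. The map sending $z$ to the norm $|A_z\cdot|$ on $\R^2$ is totally geodesic. Finally, orthogonal sums and tensor products of geodesics of norms are again geodesics, so these operations preserve harmonicity.

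The Laplacian of a function composed with a harmonic map is the trace of the pulled-back Hessian. By Lemma~\ref{lem:gauss}($ii$) and (\ref{eq:lip}), the Laplacian of $z\mapsto\Psi_R(U;Q(Y,A_z))$ is therefore at least $-4d/R$. So its mean over the circle of radius $T$ about $i$ is at least its value at $i$, up to an error that tends to $0$ as $R\to\infty$. Using Lemma~\ref{lem:gauss}($i$) to pass from the circle to $\Theta$, we find for every bounded random vector $U$ that
\begin{equation}\label{eq:submean}
\liminf_{R\to\infty}\Big(\frac1N\sum_{\vartheta\in\Theta}\Psi_R\big(U;Q(Y,g_Tr_\vartheta)\big)-\Psi_R\big(U;Q(Y,I)\big)\Big)\ge-\frac d2 .
\end{equation}

Next we pass to coordinates. Let $\mathcal G$ consist of $I$ and the values of $m$. The difference $\pi_{gY}v-\pi_Yv$ is a linear function of $\bar v$. We can therefore fix $\kappa$ so small that $Q(Y,g)$ and the norm $\|gv\|_{gY}$ agree within a factor $2$, for all $g\in\mathcal G$ and all $Y$ in the given compact set. Partition this set into finitely many Borel cells $c$. Each cell is relatively compact in a period chart and has a base point $Y_c\in c$. We take the cells so small that $\|gv\|_{gY}$ and $\|gv\|_{gY_c}$ agree within a factor $2$ for $Y\in c$ and $g\in\mathcal G$. Write $Q_c=Q(Y_c,I)$.

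From now on $c$ and $c'$ denote the cells of $Z$ and $Z'$, and $U$ and $U'$ their coordinates. Then $U'=AU$, where $A$ is the tensor product of an integral unimodular matrix with $m$. Let $Q^*$ be the pull-back of $Q_{c'}$ by $A$. By the choice of $\kappa$ and of the cells,
\begin{equation}\label{eq:eight}
\delta\big(Q^*,Q(Y_c,m)\big)\le\log8 .
\end{equation}
In particular $A$ is bounded, so $\omega=(c,c',m,A)$ has finitely many values. Note that $\omega$ is a function of $(Z,m)$, and also of $(Z',m)$. Lemma~\ref{lem:gauss}($iii$) gives, as $u\to\infty$,
\begin{align*}
\Phi_u(U\,|\,c;Q_c)-\Phi_u(U\,|\,\omega;Q_c)&\to H(\omega)-H(c)-H(m\,|\,Z),\\
\Phi_u(U'\,|\,c';Q_{c'})-\Phi_u(U'\,|\,\omega;Q_{c'})&\to H(\omega)-H(c')-H(m\,|\,Z').
\end{align*}
The pairs $(U,c)$ and $(U',c')$ have the same law. Also $\Phi_u(U'\,|\,\omega;Q_{c'})=\Phi_u(U\,|\,\omega;Q^*)$, since $|\det A|=1$. Subtracting, we obtain
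\begin{equation}\label{eq:difference}
H(m\,|\,Z')-H(m\,|\,Z)=\Phi_u(U\,|\,\omega;Q^*)-\Phi_u(U\,|\,\omega;Q_c)+o(1).
\end{equation}

We make three changes in the right-hand side. First we condition both terms on $(\omega,\theta)$ instead of $\omega$. By Lemma~\ref{lem:gauss}($iii$) this costs $o(1)$. Then we replace $Q^*$ by $Q(Y_c,g_Tr_\theta)$. By Lemma~\ref{lem:gauss}($i$), (\ref{eq:lip}) and (\ref{eq:eight}), this costs at most
$$
d\,\big(\log8+\E\dist([m],[g_Tr_\theta])\big).
$$
Both norms are now functions of $(c,\theta)$, so we may condition on $(c,\theta)$ alone, again at a cost $o(1)$.

Since $\theta$ is independent of $Z$, the law of $U$ given $(c,\theta)$ is its law given $c$. Average over $0\le u\le R$ and let $R\to\infty$. By (\ref{eq:submean}), applied in each cell, the remaining difference contributes at least $-d/2$. As $\log8+\frac12<3$, the proposition follows.
\end{proof}

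\subsection{Surfaces that remember their past: The region $\cD$}
Fix a number $T'\ge T$.

\begin{Definition}
A \emph{step} from $Y\in K$ is a move $m(t,\theta)$ with $T\le t\le T'$ and $m(t,\theta)Y\in K^\circ$. A non-empty closed set $\Lambda\subset K$ is \emph{invariant} if every forward step from a point of $\Lambda$ ends in $\Lambda$.
\end{Definition}

By Lemma~\ref{lem:circle}, there are forward steps from every $Y\in K$. Since $K^\circ$ is open, the closure of the set of surfaces reached from $Y$ by one or more forward steps is invariant. By compactness it contains a minimal invariant set. Let $\Lambda$ be a minimal invariant set, and define
$$
\cD=\{Y\in\Lambda\cap K^\circ:\ r_\psi Y\notin\Lambda\ \text{ whenever }|\psi|\ge1/T\}.
$$
Recall that after a move the tangent vector points backwards. So $\cD$ consists of the surfaces at which $\Lambda$ arrives from essentially one direction only.

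\begin{Lemma}\label{lem:D}
The set $\cD$ is open in $\Lambda$, and every forward step from a point of $\cD$ ends in $\cD$.
\end{Lemma}

\begin{proof}
Openness holds because $\Lambda$ is closed and the condition $|\psi|\ge1/T$ defines a compact set of rotations. Let $Y'=m(t,\theta)Y$ be the end of a forward step from $Y\in\cD$. If $Y'\notin\cD$, then $r_\psi Y'\in\Lambda$ for some $\psi$ with $|\psi|\ge1/T$. By (\ref{eq:back}), the forward step $m(t,2\pi-\psi)$ leads from there to $r_\theta Y$. So $r_\theta Y\in\Lambda$ with $|\theta|\ge1/T$, a contradiction.
\end{proof}

\begin{Proposition}\label{prop:empty}
The region $\cD$ is empty.
\end{Proposition}

\begin{proof}
Suppose that it is not. By minimality, from each $Y\in\Lambda$ some sequence of forward steps leads into $\cD$. The same sequence works for all points of $\Lambda$ near $Y$. By compactness, finitely many such sequences suffice for all of $\Lambda$. Let $\mathcal M$ be the finite set of moves occurring in them. Choose $\eta>0$ with $\eta(T+T')\le1$ and $\eta\log\#\mathcal M\le1$. Choose also a continuous function $\chi:\cH\to[0,1]$ that is positive exactly on $K^\circ$ and equals $1$ where $\sigma\ge2\eps$.

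We define a Markov chain on $\Lambda$. With probability $1-\eta$ we propose the move $m(T,\psi)$, with $\psi$ uniform on $\Theta$. With probability $\eta$ we propose a uniformly chosen element of $\mathcal M$. A forward move is accepted with probability equal to the value of $\chi$ at its endpoint, and other moves are rejected. After a rejection the chain stays where it is. The transition operator preserves continuous functions, so there is a stationary probability measure $\nu$. The chain cannot leave $\cD$, and from every point it enters $\cD$ with positive probability in a bounded number of transitions. Hence $\nu(\cD)=1$.

Let $Y$ have law $\nu$, and let $\theta,\varphi,\varphi'$ be uniform on $\Theta$, all independent. Perform one transition $Y'=m_0Y$, using $\psi=\theta+\varphi$. Put
$$
Z=r_\varphi Y,\qquad Z'=r_{\varphi'}Y',\qquad m=r_{\varphi'}m_0r_{-\varphi}.
$$
These satisfy the hypotheses of Proposition~\ref{prop:entropy}. Let $E$ be the event that a move of the first kind is proposed and accepted. On $E$ we have $m=r_{\varphi'+\pi}g_Tr_\theta$. By Lemma~\ref{lem:circle}, a proposal of the first kind is rejected with probability at most $2/T$. So $E$ fails with probability at most $3/T$, and
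$$
\E\dist([m],[g_Tr_\theta])\le\frac2T\cdot T+\eta(T+T')\le3 .
$$
Proposition~\ref{prop:entropy} therefore gives
\begin{equation}\label{eq:upper}
H(m\,|\,Z)-H(m\,|\,Z')\le6d .
\end{equation}

We now estimate the two entropies directly, using $\log N\le2T$. On $E$, the element $m$ determines $(\varphi',\theta)$ up to two possibilities. Hence
$$
H(\varphi',\theta\,|\,m)\le2\log2+\frac3T\cdot2\log N\le2\log2+12 .
$$
Conversely, to recover $m$ from $(\varphi',\theta)$ it suffices to know three things: whether the move was rejected or else of which kind it was, the value of $\varphi$ if $E$ fails, and the element of $\mathcal M$ if one was used. Hence
$$
H(m\,|\,\varphi',\theta)\le\log3+\frac3T\log N+\eta\log\#\mathcal M\le\log3+7 .
$$
Almost surely $r_{-\varphi'}Z'\in\cD$. By the definition of $\cD$, for given $Z'$ any two angles $\varphi'$ with this property differ by less than $1/T$ modulo $2\pi$. So $H(\varphi'\,|\,Z')\le\log(N/T)$. On the other hand $H(\varphi',\theta\,|\,Z)=2\log N$. It follows that
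\begin{align*}
H(m\,|\,Z)&\ge2\log N-2\log2-12,\\
H(m\,|\,Z')&\le\log(N/T)+\log N+\log3+7 .
\end{align*}
The difference is at least $\log T-22$. This contradicts (\ref{eq:upper}) and (\ref{eq:T}).
\end{proof}

We deduce that in $\Lambda$ every step is allowed, and that every step can be reversed.

\begin{Theorem}\label{th:reverse}
Let $\Lambda$ be a minimal invariant set and let $Y\in\Lambda\cap K^\circ$. For every step $m(t,\theta)$ from $Y$, forward or not, both $m(t,\theta)Y$ and $r_\theta Y$ belong to $\Lambda$.
\end{Theorem}

\begin{proof}
Suppose first that $Y'=m(t,\theta)Y$ belongs to $\Lambda$. As $\cD$ is empty, $r_\psi Y'\in\Lambda$ for some $\psi$ with $|\psi|\ge1/T$. Then (\ref{eq:back}) gives $r_\theta Y\in\Lambda$. This settles the case of a forward step, and reduces the second assertion to the first.

For a general step, Lemma~\ref{lem:circle} provides a forward step $m(T,\varphi)$ from $Y$ with $|\theta-\varphi|\ge1/T$. We have just seen that $r_\varphi Y\in\Lambda$. The forward step $m(t,\theta-\varphi)$ leads from $r_\varphi Y$ to $m(t,\theta)Y$.
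\end{proof}

\section{Hall's ray for an arbitrary surface}\label{sec:hall}
In this section $L$ is large, and steps are defined with
$$
T'=2\log(\eps L)-4T .
$$

\subsection{A single deep excursion}
We first look for a past and a future that together give the value $L$. The past must be accessible by steps from a prescribed surface. The nested intervals below are modelled on the constructions of bounded directions in \cite{KW} and \cite{MTW}.

\begin{Proposition}\label{prop:excursion}
There are $L_1$ and $\eps'>0$, depending only on $\cH$, with the following property. Let $L\ge L_1$ and $Y\in K$. After a rotation of $Y$, there exist $\tau\in[T,T']$ and real numbers $x$ and $x'\ge x+2$ such that:
\begin{enumerate}
\item[($i$)] the points $z_k=x+ie^{-k\tau}$, $k\ge1$, satisfy $\sigma_Y(z_k)>\eps$, and moreover $T\le\dist(i,z_1)\le T'$;
\item[($ii$)] $\sigma_Y(x+iy)\ge\eps'$ and $\sigma_Y(x'+iy)\ge\eps'$ for $0<y\le1$;
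\item[($iii$)] the minimum of $\sigma_Y$ on the geodesic from $x$ to $x'$ equals $2/L$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Since $K$ is compact, it suffices to find constants that work for all $Y$ near a given $Y_*\in K$. Rotate $Y_*$ so that it has horizontal saddle connections, and orient these to the right. They are finite in number and persist on nearby surfaces $Y$. Let $v_j=(p_j,q_j)$ be their holonomies on $Y$. Fix $\beta\ge1$ such that $1/\beta\le p_j\le\beta$ for all $j$ and all $Y$ near $Y_*$, and put $M=\beta^8$. Choose, in this order, $\eps_1\in(0,\eps]$, $\tau\ge T$, $c$ and $P\ge4/c$ such that
\begin{gather*}
C_0\Big(\frac{e\eps_1}{\sigma_0}\Big)^\alpha\le\frac1{10M},\qquad \eps_1e^\tau\ge8M^2\sigma_0,\qquad c=\eps e^{-2T-\tau},\\
\frac{C_0}{1-e^{-\alpha}}\Big(\frac{60\beta^{10}}{\sigma_0P^2}\Big)^\alpha\le\frac1{10M}.
\end{gather*}
Put $\eps'=\eps_1e^{-\tau}$.

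We claim that for $Y$ close enough to $Y_*$ and $L$ large enough, every $(p,q)\in\Hol(Y)$ with $0\le p\le4\beta^2P$ and $|q|<P/L$ is a sum of vectors $v_j$, with repetitions allowed. Otherwise, take counterexamples on surfaces tending to $Y_*$, with $L\to\infty$. Carry them to $Y_*$ by piecewise affine maps whose derivatives tend to the identity. A subsequence converges uniformly to a path that runs horizontally to the right and has its endpoints in $\Sigma$. This path is a concatenation of horizontal saddle connections. The counterexamples are eventually homotopic to it, which is a contradiction.

After a further small rotation of $Y$, we may assume that all $q_j\le0$ and that $q_1=0$.

\smallskip
\emph{The future as a function of the past.} For $s\ge0$ put $a_j(s)=p_j-q_js\ge1/\beta$. By (\ref{eq:value}), for $0\le x<x'$,
$$
V_{v_j}(x,x')=\int_x^{x'}\frac{ds}{a_j(s)^2},\qquad V_{v_1}(x,x')=\frac{x'-x}{p_1^2}.
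$$
So for each $x\ge0$ there is a unique $f(x)>x$ with $\max_jV_{v_j}(x,f(x))=L$. If the maximum is attained at $j$, then
\begin{equation}\label{eq:width}
L/\beta^2\le La_j(x)a_j(f(x))=f(x)-x\le Lp_1^2\le L\beta^2 .
\end{equation}
The function $f$ is continuous and piecewise linear fractional. On a piece where $j$ gives the maximum, $f'(x)=a_j(f(x))^2/a_j(x)^2$. Hence $1\le f'\le M$ by (\ref{eq:width}).

Let $J_0=[0,cL]$. The intervals $J_0$ and $f(J_0)$ lie in $[0,2\beta^2L]$ and have length at least $cL$. Call $(p,q)\in\Hol(Y)$ \emph{steep} if $|q|\ge P/L$. A vector $v$ that is not steep is either, up to sign, a sum of vectors $v_j$, or has $|p|>4\beta^2P$. In the first case there is a $j$ with $|p-qs|\ge a_j(s)$ for all $s\ge0$. In the second case $|p-qs|\ge2\beta^2P$ on $[0,2\beta^2L]$. In both cases
\begin{equation}\label{eq:notsteep}
V_v(x,f(x))\le L\qquad\text{for }x\in J_0 .
\end{equation}
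For a steep vector, $|p-qs|$ reaches $Pc/2\ge1$ on every interval of length $cL$. So for $J=J_0$ and for $J=f(J_0)$,
\begin{equation}\label{eq:start}
\max_{s\in J}|p-qs|\ge1/\beta\qquad\text{for all }(p,q)\in\Hol(Y).
\end{equation}

Let $\mathcal E$ be the set of $s$ such that $\sigma_Y(s+ie^n)\le30\beta^4/L$ for some integer $n$ with $1\le e^n\le2\beta^4L/P^2$. By (\ref{eq:start}), Theorem~\ref{th:MW} applies at height $e^n$ with $\rho=\sigma_0/(\beta^2e^n)$. Summing over $n$ and using the choice of $P$, we see that $\mathcal E$ occupies a proportion at most $1/(10M)$ of each of $J_0$ and $f(J_0)$.

\smallskip
\emph{The choice of the past.} Put $y_k=e^{-k\tau}$ and assume $cL\ge1$. We construct closed intervals $J_0\supset J_1\supset\cdots$ and points $x_k\in J_k$ such that, for $k\ge1$,
\begin{equation}\label{eq:nested}
|J_k|=y_k/M,\qquad \sigma_Y(x_k+iy_k)>e\eps,\qquad \sigma_Y(f(x_k)+iy_k)>e\eps_1 .
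\end{equation}
Suppose that $J_{k-1}$ has been found. Theorem~\ref{th:MW} applies at height $y_k$ with $\rho=\sigma_0$, both on $J_{k-1}$ and on $f(J_{k-1})$. For $k=1$ this follows from (\ref{eq:start}), and for $k>1$ from (\ref{eq:rho}) with $b=1/M$. By (\ref{eq:T}), the first inequality in (\ref{eq:nested}) excludes at most a tenth of $J_{k-1}$. The second excludes a proportion at most $1/(10M)$ of $f(J_{k-1})$, and so at most a tenth of $J_{k-1}$. We can thus choose $x_k$, and then $J_k$. For $k=1$ we also require that $x_1,f(x_1)\notin\mathcal E$, which excludes at most two more tenths.

Let $x$ be the point common to all $J_k$, and let $x'=f(x)$. For large $L$ we have $x'\ge x+2$. Both $|x-x_k|$ and $|x'-f(x_k)|$ are at most $y_k$. So $\sigma_Y(x+iy_k)>\eps$ and $\sigma_Y(x'+iy_k)>\eps_1$ for all $k\ge1$, which gives ($ii$). Since
$$
T\le\tau\le\dist(i,z_1)\le2\log(1+cL)+\tau\le T',
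$$
we also have ($i$).

\smallskip
\emph{The steep vectors.} By (\ref{eq:notsteep}) and the definition of $f$, property ($iii$) follows if $V_v(x,x')\le L$ for every steep $v=(p,q)$. Suppose that $V_v(x,x')>L$. By (\ref{eq:width}), the product $|p-qx|\,|p-qx'|$ is less than $\beta^2$, while its larger factor is at least $|q|L/(2\beta^2)$. So $|q|\,|p-qs|<2\beta^4/L$ for $s=x$ or for $s=x'$. Put
$$
y=\frac{2\beta^4}{Lq^2}\le\frac{2\beta^4L}{P^2}.
$$
Then
$$
\sigma_Y(s+iy)\le\frac{(p-qs)^2}{y}+q^2y\le\frac{4\beta^4}{L}.
$$
For large $L$ this is less than $\eps'$, so $y>1$ by ($ii$). Let $e^n\le y<e^{n+1}$. The point $s+iy$ lies within distance $2$ of $x_1+ie^n$ or of $f(x_1)+ie^n$. As $4e^2<30$, one of $x_1$ and $f(x_1)$ belongs to $\mathcal E$, contrary to our choice.
\end{proof}

\subsection{Hall's ray}
We now string excursions together. A geodesic segment \emph{follows} a side of a path if its endpoints lie within distance $T$ of the corresponding endpoints of the side. By convexity, the whole segment then lies within distance $T$ of the side. Both ends of a step lie in $K$. So on every segment that follows a step,
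\begin{equation}\label{eq:ordinary}
\sigma\ge\eps e^{-T'/2-T}=e^T/L>2/L .
\end{equation}
Put $t_*=\max\{T,\log(\sigma_0/\eps')\}$, and fix $L_0\ge L_1$ such that
\begin{equation}\label{eq:L0}
\eps'e^{-t_*-T}>2/L_0 .
\end{equation}
The number $L_0$ depends only on $\cH$.

\begin{Definition}
An \emph{$n$-passage} from $Y\in K$ is a finite sequence of forward moves that takes $Y$ into $K^\circ$ and has the following two properties. On every segment that follows one of its sides, $\min\sigma_Y>2e^{-1/n}/L$. For at least one side, $\min\sigma_Y<2e^{1/n}/L$ on every segment that follows this side.
\end{Definition}

\begin{Lemma}\label{lem:passage}
Let $L\ge L_0$ and $n\ge1$. There is a number $\ell_n$ such that every surface in $K$ has an $n$-passage of total length at most $\ell_n$.
\end{Lemma}

\begin{proof}
The segments that follow a given side form a compact family. So an $n$-passage from one surface is also an $n$-passage from all nearby surfaces. By compactness it suffices to find one from each $Y_0\in K$.

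The closure of the set reached from $Y_0$ by forward steps contains a minimal invariant set $\Lambda$. Choose a point of $\Lambda\cap K^\circ$, and let $Y$, $x$, $x'$ and $z_k$ be the rotated surface and the points given by Proposition~\ref{prop:excursion}. By ($i$), each side of the broken geodesic $i,z_1,z_2,\ldots$ is a step. For $k\ge1$, the tangent vector $A_{z_k}$ points straight down, towards $z_{k+1}$. Applying Theorem~\ref{th:reverse} to these steps in turn, we find that
\begin{equation}\label{eq:inLambda}
A_{z_k}Y\in\Lambda\qquad\text{for all }k\ge1 .
\end{equation}
Thus $\Lambda$ arrives at $z_k$ from below, that is, from the past $x$.

Let $z_k'=x'+ie^{-k\tau}$. The side $[z_k,z_k']$ leaves $z_k$ upwards, so for large $k$ it is given by a forward move from $A_{z_k}Y$. Its points of height at most $1$ lie within distance $1$ of the two vertical rays in ($ii$). Consider a segment that follows this side. At its points of height at most $e^{-T}$ we have $\sigma_Y\ge\eps'e^{-T-1}>2/L$, by (\ref{eq:L0}). The same bound holds at such points of the geodesic from $x$ to $x'$. As $k\to\infty$, the remaining part of the segment converges to the remaining compact arc of that geodesic, uniformly over all segments that follow the side. By ($iii$), we can fix $k$ so large that
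$$
2e^{-1/n}/L<\min\sigma_Y<2e^{1/n}/L
$$
on all these segments.

We have $\sigma_Y(z_k')\ge\eps'$. By Lemma~\ref{lem:circle}, some forward move of length $t_*$ leads from there into $K^\circ$. By (\ref{eq:L0}), $\sigma_Y>2/L$ on every segment that follows this move. So the two moves form an $n$-passage from $A_{z_k}Y$, and hence from every nearby surface. By (\ref{eq:inLambda}), such a nearby surface can be reached from $Y_0$ by forward steps. In view of (\ref{eq:ordinary}), these steps and the two moves together form an $n$-passage from $Y_0$.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{th:main}.}
Let $X\in\cH$ and $L\ge L_0$. Begin with an arbitrary move. By Lemma~\ref{lem:circle}, a sufficiently long forward move then leads into $K$. Continue with a $1$-passage, a $2$-passage, and so on. By Lemma~\ref{lem:path}, the vertices of the resulting path stay within distance $T$ of a ray $t\mapsto[g_tr_\theta]$.

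Project the vertices to this ray. The segments between consecutive projections follow the sides of the path, cover the ray, and tend to infinity. By the definition of a passage,
$$
\liminf_{t\to\infty}\sigma(g_tr_\theta X)=2/L .
$$
Hence $L_X(\theta)=L$ by (\ref{eq:vorobets}).\qed

\begin{Example}
Let $\gamma\in\R\setminus\Z$, and let $X$ be the torus $\R^2/\Z^2$ with marked points $(0,0)$ and $(\gamma,0)$. For irrational $\gamma$ this is not a Veech surface. Here $\sigma_X(z)$ is the minimum of $|p-qz|^2/y$ over the non-zero vectors of $\Z^2\cup((\gamma,0)+\Z^2)$. Theorem~\ref{th:main} thus gives an absolute constant $c_0>0$ such that, for every such $\gamma$ and every $0<c\le c_0$, some real number $x$ satisfies
$$
\min\Big\{\liminf_{|q|\to\infty}|q|\,|qx-p|,\ \liminf_{|q|\to\infty}|q|\,|qx-p-\gamma|\Big\}=c,
$$
where $p$ and $q$ run through the integers.
\end{Example}

\subsection{Metrical results}
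Between two passages we are free to insert forward steps. This yields many directions with the same Lagrange value.

\begin{Theorem}\label{th:dimension}
There is a constant $C$, depending only on $\cH$, such that for every $X\in\cH$, every $L\ge L_0$ and every non-empty open arc $J$ of directions,
$$
\dim_H\{\theta\in J: L_X(\theta)=L\}\ge1-\frac{C}{\log L}.
$$
\end{Theorem}

\begin{proof}
In the proof of Theorem~\ref{th:main}, take a long first move in a direction belonging to $J$. By Lemma~\ref{lem:path}, the direction of the limiting ray then lies in $J$.

By Lemma~\ref{lem:circle}, at each $Y\in K$ at least half of the angles in $\R/2\pi\Z$ give forward steps of length $T'$. Among these we can select
$$
b=\lceil e^{T'}/(11T)\rceil
$$
angles that are pairwise at least $17Te^{-T'}$ apart. Call the corresponding steps \emph{free}. Fix an $n$-passage of length at most $\ell_n$ for each $n$ and each surface in $K$. Before the $n$-passage, insert $\lceil n(\ell_1+\cdots+\ell_n)\rceil$ free steps. By (\ref{eq:ordinary}), every sequence of choices in $\{1,\ldots,b\}^{\mathbb N}$ gives a direction $\theta\in J$ with $L_X(\theta)=L$. The length of the path up to the end of the $j$th free step is at most $S_j$, where $S_j=jT'+o(j)$ is increasing and does not depend on the choices.

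Suppose that two sequences first differ at the $j$th choice, made at the vertex $w$. By Lemma~\ref{lem:path}, their limit points subtend an angle at least $e^{-T'}$ at $w$. At $i$ they therefore subtend an angle at least $e^{-T'-\dist(i,w)}\ge e^{-S_j}$.

Now let $0<s<(\log b)/T'$, and consider an arc of length $r$ with $e^{-S_{j+1}}\le r<e^{-S_j}$. All sequences whose directions lie in this arc have the same first $j$ choices. They lie in a cylinder of uniform measure $b^{-j}$, and $b^{-j}\le r^s$ when $r$ is small. So every sufficiently fine cover of our directions by arcs satisfies $\sum r^s\ge1$. The dimension is thus at least
$$
\frac{\log b}{T'}\ge1-\frac{\log(11T)}{2\log(\eps L)-4T},
$$
and the theorem follows.
\end{proof}

\renewcommand{\refname}{Bibliography}
\begin{thebibliography}{AMU2}

\bibitem[AMU1]{AMU1} Artigiani, M., Marchese, L. and Ulcigrai, C. -- \emph{The Lagrange spectrum of a Veech surface has a Hall ray}, Groups Geom. Dyn. \textbf{10} (2016), 1287--1337.

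\bibitem[AMU2]{AMU2} Artigiani, M., Marchese, L. and Ulcigrai, C. -- \emph{Persistent Hall rays for Lagrange spectra at cusps of Riemann surfaces}, Ergodic Theory Dynam. Systems \textbf{40} (2020), 2017--2072.

\bibitem[BH]{BH} B\'enard, T. and He, W. -- \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, arXiv:2409.03300.

\bibitem[BRH]{BRH} Brown, A. and Rodriguez Hertz, F. -- \emph{Entropy formula for Furstenberg entropy: invariance principle and exact dimensionality of contracting stationary measures}, arXiv:2611.41798.

\bibitem[BZ]{BZ} B\'enard, T. and Zhang, Z. -- \emph{Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime}, arXiv:2605.27008.

\bibitem[CCM]{CCM} Chaika, J., Cheung, Y. and Masur, H. -- \emph{Winning games for bounded geodesics in moduli spaces of quadratic differentials}, J. Mod. Dyn. \textbf{7} (2013), 395--427.

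\bibitem[CF]{CF} Cusick, T.W. and Flahive, M.E. -- \emph{The Markoff and Lagrange spectra}, Math. Surveys Monogr. \textbf{30}, Amer. Math. Soc., 1989.

\bibitem[EM]{EM} Eskin, A. and Mirzakhani, M. -- \emph{Invariant and stationary measures for the $SL(2,\R)$ action on moduli space}, Publ. Math. IH\'ES \textbf{127} (2018), 95--324.

\bibitem[EMM]{EMM} Eskin, A., Mirzakhani, M. and Mohammadi, A. -- \emph{Isolation, equidistribution, and orbit closures for the $SL(2,\R)$ action on moduli space}, Ann. of Math. \textbf{182} (2015), 673--721.

\bibitem[ES]{ES} Eells, J. and Sampson, J.H. -- \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. \textbf{86} (1964), 109--160.

\bibitem[F]{F} Forni, G. -- \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. \textbf{155} (2002), 1--103.

\bibitem[H]{H} Hall, M. -- \emph{On the sum and product of continued fractions}, Ann. of Math. \textbf{48} (1947), 966--993.

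\bibitem[HMU]{HMU} Hubert, P., Marchese, L. and Ulcigrai, C. -- \emph{Lagrange spectra in Teichm\"uller dynamics via renormalization}, Geom. Funct. Anal. \textbf{25} (2015), 180--255.

\bibitem[K]{K} Kittle, S. -- \emph{Absolutely continuous self-similar measures with exponential separation}, arXiv:2103.12684.

\bibitem[KW]{KW} Kleinbock, D. and Weiss, B. -- \emph{Bounded geodesics in moduli space}, Int. Math. Res. Not. (2004), no.~30, 1551--1560.

\bibitem[MTW]{MTW} Marchese, L., Trevi\~no, R. and Weil, S. -- \emph{Diophantine approximations for translation surfaces and planar resonant sets}, Comment. Math. Helv. \textbf{93} (2018), 225--289.

\bibitem[MW]{MW} Minsky, Y. and Weiss, B. -- \emph{Nondivergence of horocyclic flows on moduli space}, J. Reine Angew. Math. \textbf{552} (2002), 131--177.

\bibitem[PaP]{PaP} Payar\'o, M. and Palomar, D.P. -- \emph{Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels}, IEEE Trans. Inform. Theory \textbf{55} (2009), 3613--3628. Numbering as in arXiv:0903.1945.

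\bibitem[PP]{PP} Parkkonen, J. and Paulin, F. -- \emph{Prescribing the behaviour of geodesics in negative curvature}, Geom. Topol. \textbf{14} (2010), 277--392.

\bibitem[SM]{SM} \emph{Stationary measures on compact abelian groups}, preprint, arXiv:2612.45462.

\end{thebibliography}
\end{document}
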